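\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,booktabs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hone}{\dot H^1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\Imp}{Im}
\DeclareMathOperator{\Rep}{Re}
\DeclareMathOperator{\dv}{div}
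\allowdisplaybreaks[2]

\title[Failure of soliton resolution]{Failure of soliton resolution for the four-dimensional energy-critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We disprove the soliton resolution conjecture in the energy space for the focusing energy-critical nonlinear Schr\"odinger equation on $\R^4$. Let $W$ be the ground state. At every energy above $14E(W)$ we construct a forward-global solution, bounded in $H^1$, that is not asymptotic in $\dot H^1$ to a free wave plus finitely many solitons along any sequence of times. The solution emits no radiation and concentrates exactly fourteen ground states, so the expected energy identity fails. It is a Galilean boost of a nonradial pure multi-bubble solution of finite mass. The construction rests on a virial monotonicity formula that detects a logarithmic correction to the scaling of the interaction between the bubbles.
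\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The equation and the ground state}
We study the focusing cubic Schr\"odinger equation in four dimensions,
\begin{equation}\label{eq:nls}
 i\partial_tu+\Delta u+|u|^2u=0,\qquad u(0)=u_0\in\Hone(\R^4).
\end{equation}
Its flow conserves the energy and, when it is finite, the mass:
\[
 E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4,\qquad M(u)=\int|u|^2 .
\]
The energy is invariant under the scaling of the equation. On solutions of finite mass one also has the Galilean symmetry
\begin{equation}\label{eq:boost}
 u^\kappa(t,x)=e^{i\kappa\cdot x-i|\kappa|^2t}\,u(t,x-2\kappa t),\qquad\kappa\in\R^4 .
\end{equation}
The ground state and its rescalings, also called bubbles, are
\[
 W(x)=\Bigl(1+\frac{|x|^2}8\Bigr)^{-1},\qquad
 W_\ell(x)=\frac1\ell W\Bigl(\frac x\ell\Bigr)=\frac{8\ell}{8\ell^2+|x|^2}.
\]
They solve $-\Delta W=W^3$, and their mass diverges logarithmically. With $c_0=128\pi^2$,
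\begin{equation}\label{eq:W-int}
 \int_{|x|\le r}W_\ell^2=c_0\ell^2\Bigl(\log\frac r\ell+O(1)\Bigr)\quad(r\ge\ell),
 \qquad \int W_\ell^3=\frac{c_0}4\,\ell .
\end{equation}

Solutions of the energy-critical equation with $E(u)\le E(W)$ and $\|\nabla u_0\|_2\le\|\nabla W\|_2$ are now classified in every dimension. Below the ground state energy they scatter. This is due to Kenig and Merle \cite{KM} for radial data, and for general data to Killip and Visan \cite{KV} when $d\ge5$, Dodson \cite{Dodson} when $d=4$, and Su and Zhao \cite{SZ} when $d=3$; see also \cite{CH}. At the ground state energy they scatter or converge to a ground state in each time direction. The radial case was settled in \cite{DM,LZ}. The symmetry assumption was removed in \cite{SZ5} for $d\ge5$, in \cite{MMMZ} for $d=4$, and by Chen and Wang \cite{ChenWang} for $d=3$. The upper kinetic branch is studied in \cite{Upper}.

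These theorems are the lowest-energy cases of the \emph{soliton resolution conjecture}. It predicts that a global solution that is bounded in the energy space decomposes into a free wave, finitely many rescaled solitons, and an error that tends to zero in $\Hone$. The conjecture is recorded as open in \cite{Jendrej,JLX}. It agrees with the concentrating solutions of Ortoleva and Perelman \cite{OP} and with the two-bubble solutions of Jendrej \cite{Jendrej} and of Jendrej, Li and Xu \cite{JLX}. For the energy-critical wave equation in dimensions three to five, it holds along a sequence of times without any symmetry assumption \cite{DJKM}.

\subsection{Main results}
We show that the conjecture fails for \eqref{eq:nls}, even in the following weak form.

\begin{definition}\label{def:resolve}
A forward-global solution $u$ \emph{resolves along} $t_n\to\infty$ if there are $u_+\in\Hone$, an integer $N\ge0$, a compact set $\mathcal C\subset\Hone$, and sequences $Q^k_n\in\mathcal C$, $\lambda^k_n>0$, $x^k_n\in\R^4$ such that
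\begin{equation}\label{eq:resolve}
 \Bigl\|u(t_n)-e^{it_n\Delta}u_+-\sum_{k=1}^N\frac1{\lambda_n^k}Q_n^k\Bigl(\frac{\cdot-x_n^k}{\lambda_n^k}\Bigr)\Bigr\|_{\Hone}\to0 .
\end{equation}
\end{definition}

The profiles are not required to solve any equation. The definition therefore covers stationary solutions with arbitrary phases, finite-energy traveling waves, and all solutions that are compact modulo symmetries in the sense of \cite{DKM}.

\begin{theorem}[Failure of soliton resolution]\label{thm:failure}
For every $\mathcal E>14E(W)$ there is a solution $u\in C([0,\infty);H^1(\R^4))$ of \eqref{eq:nls}, bounded in $H^1$ and of energy $\mathcal E$, with the following properties.
\begin{enumerate}
\item It has no radiation: $e^{-it\Delta}u(t)\rightharpoonup0$ in $H^1$ as $t\to\infty$.
\item There are a scale $\ell(t)\to0$, phases $\theta_j(t)$, and centers $x_j(t)$ whose mutual distances tend to infinity, such that
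\[
 \Bigl\|u(t)-\sum_{j=0}^{13}e^{i\theta_j(t)}W_{\ell(t)}(\cdot-x_j(t))\Bigr\|_{L^4}\to0 .
\]
\item It does not resolve along any sequence $t_n\to\infty$.
\end{enumerate}
\end{theorem}

The amount of energy $\mathcal E-14E(W)$, which is arbitrary, is thus carried neither by solitons nor by radiation.

We obtain these solutions by boosting a single one. Identify $\R^4$ with $\C^2$ and place signed points on two orthogonal regular heptagons:
\[
 p_j=(e^{2\pi ij/7},0),\quad\sigma_j=1,\qquad
 p_{7+j}=(0,e^{2\pi ij/7}),\quad\sigma_{7+j}=-1\qquad(0\le j\le6).
\]
Set
\[
 U_{\ell,L}(x)=\sum_{j=0}^{13}\sigma_jW_\ell(x-Lp_j).
\]
No term of this sum is in $L^2$, but the tails cancel and the sum is.

\begin{theorem}[A pure multi-bubble of finite mass]\label{thm:bubbles}
There are a nonzero solution $u\in C([0,\infty);H^1(\R^4))$ of \eqref{eq:nls}, with $E(u)=14E(W)$ and zero momentum, and functions $\theta,\ell,L$ such that, as $t\to\infty$,
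\[
 \|u(t)-e^{i\theta(t)}U_{\ell(t),L(t)}\|_{H^1}\to0,\qquad
 \ell(t)^2\log t\to\frac{M(u)}{896\pi^2},\qquad
 L(t)\sim\frac{t^{1/2}}{(\log t)^{1/4}}.
\]
Here $\sim$ means that the ratio stays between two positive constants.
\end{theorem}

The mass of this solution lies in the necks $\ell\ll|x-Lp_j|\ll L$, spread over about $\log L$ dyadic scales. It carries no energy in the limit. After the boost \eqref{eq:boost} it carries the energy $\frac12|\kappa|^2M(u)$. No finite family of profiles can capture this energy, and it does not disperse.

Table~\ref{tab:bubbles} compares Theorem~\ref{thm:bubbles} with the earlier constructions known to us. For the wave equation, multi-bubbles at distinct points were built in \cite{JM,GJZ}. Bubbles on linked circles appear in the elliptic constructions of \cite{dPMPP}.

\begin{table}[htbp]
\centering\small
\caption{Pure multi-bubble solutions of the energy-critical NLS.}
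\label{tab:bubbles}
\begin{tabular}{@{}cll@{}}
\toprule
Dimension & Configuration & Reference\\
\midrule
$d\ge7$ & two concentric bubbles & Jendrej \cite{Jendrej}\\
$d=6$ & two concentric bubbles & Jendrej--Li--Xu \cite{JLX}\\
$d=4$ & fourteen separating bubbles & Theorem~\ref{thm:bubbles}\\
\bottomrule
\end{tabular}
\end{table}

Chen, Holmer and Shen \cite{CHS} recently disproved the fixed-profile form of the conjecture for the three-dimensional wave equation. In their example one soliton has different limiting shapes along different sequences of times. In Theorem~\ref{thm:failure} the shapes converge, and it is the decomposition itself that fails along every sequence. Our result makes no claim about radial solutions, generic data, or other dimensions.

\subsection{Outline of the proof}
At fixed mass $M\approx14c_0\ell^2\log L$, the bubbles attract with potential energy $-M/(2L^2\log L)$. Their kinetic energy is $M\dot L^2/8$. The orbit on which these add up to zero satisfies $L\dot L=2(\log L)^{-1/2}$. Because of the logarithm, $L\ll\sqrt t$. The tails of the bubbles therefore cancel before they reach the distance $\sqrt t$ at which they could disperse.

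As in \cite{Merle,Martel,Jendrej}, we start from widely separated bubbles, prove uniform estimates and take a weak limit. The unstable mode is removed by shooting, as in \cite{CMM}. The main task is to show that the bubbles keep their mass.

Put $\mu=\ell/L$. Conservation of energy bounds the square of the remainder by $\mu^2$. The potential is almost homogeneous of degree $-2$, so the leading term in the virial identity is only $-14c_0\mu^2/\log L$. Localization errors of size $o(\mu^2)$ are thus too large. We use two weights for which the quadratic terms have a sign, one around each bubble and one outside the cluster. The inner weight produces a term linear in the remainder, which is proportional to the angular velocity of the phase. This velocity has large rapid oscillations. We remove them by deforming the amplitude of the bubble through all scales of the neck. What remains is positive, because the interaction is attractive.

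The resulting monotonicity formula controls the flux of mass out of the cluster. This use of a virial estimate recalls Merle and Rapha\"el \cite{MR}. Virial corrections and corrected modulation parameters appear in \cite{RS,Jendrej,JL,Rodriguez}, and a Galilean frame with vanishing local momentum is used in \cite{DoMu}.

Section~\ref{sec:prelim} contains the preliminaries. Section~\ref{sec:frame} introduces a frame moving with one bubble, and Section~\ref{sec:phase} computes the phase. The monotonicity formula is proved in Section~\ref{sec:mono} and the two theorems in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and local theory}
We write $\langle f,g\rangle=\Rep\int f\bar g$ and $E'(f)=-\Delta f-|f|^2f$. A dot denotes a time derivative. Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and put $\chi_r(y)=\chi(|y|/r)$. A \emph{logarithmic cutoff} between $r_1\ll r_2$ is a radial function $0\le\tilde\chi\le1$ that equals $1$ for $|y|\le r_1$ and $0$ for $|y|\ge r_2$, with $|y||\nabla\tilde\chi|\lesssim1/\log(r_2/r_1)$.

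Equation \eqref{eq:nls} is locally well posed in $\Hone$ and in $H^1$ \cite{CW,KM}. If $\|u_0\|_{\Hone}\le A$ and $\|e^{it\Delta}u_0\|_{L^6(I\times\R^4)}$ is small in terms of $A$, the solution exists on $I$, and the Strichartz norms of $\nabla u$ are bounded in terms of $A$. We use the following consequence.
\begin{itemize}
\item[(LT)] If $u(t_0)$ is sufficiently close in $\Hone$ to $e^{i\theta}U_{\ell,L}$, then $u$ exists for $|t-t_0|\le c\ell^2$, with uniformly bounded Strichartz norms of $\nabla u$.
\end{itemize}

Let $J(f)=\Imp(\bar f\nabla f)$. For a vector field $Y$, with repeated indices summed, put
\[
 q_Y(f)=\int\partial_kY_l\Rep(\partial_kf\,\partial_l\bar f)-\frac14(\Delta\dv Y)|f|^2,\qquad
 \cV_Y(f)=2q_Y(f)-\frac12\int(\dv Y)|f|^4 .
\]
For $H^1$ solutions and smooth compactly supported $a$ and $Y$, the local conservation laws read
\begin{equation}\label{eq:laws}
 \ddt\int a|u|^2=2\int\nabla a\cdot J(u),\qquad\ddt\int Y\cdot J(u)=\cV_Y(u).
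\end{equation}
Moreover $\cV_Y(f)=0$ if $f$ is a ground state with any phase, scale and center.

\subsection{The configuration}
Let $\mathfrak G\subset O(4)$ be generated by the three maps that send $(x',x'')\in\C^2$ to $(e^{2\pi i/7}x',x'')$, $(\overline{x'},x'')$ and $(x'',x')$. Let $\sigma(O)=-1$ if $O\in\mathfrak G$ exchanges the two planes, and $\sigma(O)=1$ otherwise. We call $f$ \emph{symmetric} if $f\circ O=\sigma(O)f$ for all $O\in\mathfrak G$. The flow preserves this property, and $U_{\ell,L}$ has it. A symmetric function has no spherical harmonics of degree $0$ or $1$. If it is in $H^1$, its momentum $\int J(f)$ vanishes.

Write $p=p_0=(1,0,0,0)$. Since $\sum_{j=1}^6\sin^{-2}(\pi j/7)=16$,
\begin{equation}\label{eq:sums}
 \sum_j\sigma_j=0,\qquad\sum_j\sigma_jp_j=0,\qquad
 \sum_{j\ne0}\frac{\sigma_j}{|p-p_j|^2}=4-\frac72=\frac12 .
\end{equation}
The positivity of the last sum is the reason for using heptagons.

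\begin{lemma}\label{lem:U}
Let $U=U_{\ell,L}$. As $\mu=\ell/L\to0$,
\begin{gather*}
 |U|+|x||\nabla U|\lesssim\ell L^2|x|^{-4}\quad(|x|\ge\tfrac32L),\qquad
 \|U\|_{4/3}\lesssim\ell L,\qquad\|E'(U)\|_{4/3}\lesssim\mu^2,\\
 M(U)=14c_0\ell^2\bigl(\log(1/\mu)+O(1)\bigr),\qquad
 E(U)=14E(W)-7c_0\mu^2+o(\mu^2).
\end{gather*}
\end{lemma}

\begin{proof}
The decay follows from Taylor's formula and the first two identities in \eqref{eq:sums}. Write $W^j=W_\ell(\cdot-Lp_j)$. On $|x-Lp_j|\le L/5$ the other bubbles are $O(\ell/L^2)$. Together with \eqref{eq:W-int} and $\|W_\ell^2\|_{4/3}\sim\ell$, this gives the next three estimates. Finally, $-\Delta W^j=(W^j)^3$ gives
\[
 E(U)=14E(W)-\frac12\sum_{j\ne k}\sigma_j\sigma_k\int(W^j)^3W^k+O(\mu^4\log(1/\mu)).
\]
The integral equals $2c_0\mu^2|p_j-p_k|^{-2}+o(\mu^2)$, and we apply \eqref{eq:sums}.
\end{proof}

\subsection{Coercivity and modulation}
For $h=h_1+ih_2$, let
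\begin{gather*}
 \cL_+=-\Delta-3W^2,\qquad\cL_-=-\Delta-W^2,\qquad\mathcal Ah=\cL_-h_2-i\cL_+h_1,\\
 V(h)=\int W^2(3h_1^2+h_2^2),\qquad Q(h)=\|\nabla h\|_2^2-V(h),\qquad\Lambda=1+y\cdot\nabla .
\end{gather*}
We need two known facts.

First, $Q$ has negative index one on $\Hone$, and its kernel is $\mathcal Z=\operatorname{span}_\R\{iW,\Lambda W,\partial_1W,\dots,\partial_4W\}$. Indeed, stereographic projection shows that the eigenvalues of $-\Delta f=\lambda W^2f$ are $1,3,6,\dots$, the first two having multiplicities $1$ and $5$; see \cite{BE}.

Second, by \cite[Lemma 5.1]{DM} there are $e_0>0$ and nonzero radial Schwartz functions $\cY_+$ and $\cY_-=\overline{\cY_+}$ with $\mathcal A\cY_\pm=\pm e_0\cY_\pm$.

Put $\alpha_\pm(h)=Q(h,\cY_\mp)$, using the bilinear form of $Q$. These functionals are pairings with radial Schwartz functions. They vanish on $\mathcal Z$, and $\alpha_\pm(\mathcal Ah)=\pm e_0\alpha_\pm(h)$. Fix a nonzero radial $\Gamma\ge0$ in $C_c^\infty(\{|y|<1\})$ and set
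\[
 \Pi h=\Bigl(\int h_1\Gamma,\ \int h_2\Gamma,\ \int h_1\,y\,\Gamma\Bigr)\in\R^6,\qquad
 \cP=(\Pi,\alpha_+,\alpha_-).
\]
On $0<|y|<1$ we have $W>0$, $\Lambda W>0$ and $\partial_rW<0$. Hence $\Pi$ is an isomorphism on $\mathcal Z$.

\begin{lemma}\label{lem:coercive}
There is $c>0$ such that $V(h)\le(1-c)\|\nabla h\|_2^2+c^{-1}|\cP h|^2$ for all $h\in\Hone$.
\end{lemma}

\begin{proof}
The form $V$ is weakly continuous. If the lemma fails, we therefore find $h\ne0$ with $Q(h)\le0$ and $\cP h=0$. We have $Q(\cY_\pm)=0$ and $Q(\cY_+-\cY_-)>0$, so $Q$ is nondegenerate and indefinite on the span of $\cY_\pm$. As the index is one, $Q$ is nonnegative on the $Q$-orthogonal complement of this span, and its null vectors there lie in $\mathcal Z$. Thus $h\in\mathcal Z$ and $\Pi h=0$, a contradiction.
\end{proof}

Let $L_0$ be a large constant. In the rest of this section and in Sections~\ref{sec:frame}--\ref{sec:mono}, implicit constants do not depend on $L_0$, and $o(1)$ tends to zero uniformly as $L_0\to\infty$.

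\begin{definition}\label{def:adm}
A symmetric solution $u\in C(I;H^1)$ with $E(u)\le14E(W)$ is \emph{admissible} on $I$ if there are continuous functions $\theta,\ell,L$ such that
\[
 \mu=\ell/L,\qquad g=e^{-i\theta}u-U_{\ell,L},\qquad
 \varepsilon(y)=e^{-i\theta}\ell\,u(Lp+\ell y)-W(y)
\]
satisfy $\Pi\varepsilon=0$ and
\begin{equation}\label{eq:adm}
 L\ge L_0,\qquad\tfrac12\le\ell^2\log L\le2,\qquad\|g\|_{\Hone}\le\mu^{1/2},\qquad|\alpha_\pm(\varepsilon)|\le\mu^{3/2}.
\end{equation}
\end{definition}

Three components of $\Pi\varepsilon$ vanish by symmetry. By the implicit function theorem, the other three determine $(\theta,\ell,L)$ locally. The parameters depend continuously on $u$, and they are $C^1$ in time because $u\in C^1(I;H^{-1})$. Conjugate time reversal exchanges $\alpha_+$ and $\alpha_-$ and preserves admissibility.

\begin{lemma}[Modulation]\label{lem:mod}
An admissible solution satisfies $\|g\|_{\Hone}\lesssim\mu$ and
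\begin{gather}
 \ell^2|\dot\theta|+\ell|\dot\ell|+\ell|\dot L|\lesssim\|\varepsilon\|_{L^4(|y|\le1)}\lesssim\mu,\label{eq:rough}\\
 \ell^2\ddt\frac{\alpha_\pm(\varepsilon)}{\mu^{3/2}}=\pm e_0\frac{\alpha_\pm(\varepsilon)}{\mu^{3/2}}+O(\mu^{1/2}).\label{eq:modes}
\end{gather}
\end{lemma}

\begin{proof}
Let $\tilde\chi_j$ be a logarithmic cutoff between $\sqrt{\ell L}$ and $L/10$, centered at $Lp_j$. Hardy's inequality gives $\sum_j\|\nabla(\tilde\chi_jg)\|_2^2\le(1+o(1))\|\nabla g\|_2^2$. Also $\|U^2-\sum_j(\tilde\chi_jW^j)^2\|_2=o(1)$. On the rescaling of $\tilde\chi_0g$, the value of $\cP$ is $\cP\varepsilon+O(\mu^2)=O(\mu^{3/2})$. By Lemma~\ref{lem:coercive} and symmetry,
\[
 \int U^2(3g_1^2+g_2^2)\le(1-c/2)\|\nabla g\|_2^2+C\mu^3 .
\]
Expanding $E(U+g)\le14E(W)$ and using Lemma~\ref{lem:U}, we get $\|g\|_{\Hone}\lesssim\mu$.

It follows that $\|\varepsilon\|_{L^4(|y|\le1/(5\mu))}\lesssim\mu$, while $\|\varepsilon\|_4\lesssim1$. The equation for $\varepsilon$ is
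\[
 \ell^2\partial_t\varepsilon=\mathcal A\varepsilon+O(W|\varepsilon|^2+|\varepsilon|^3)
 +(-i\ell^2\dot\theta+\ell\dot\ell\Lambda+\ell\dot L\partial_1)(W+\varepsilon).
\]
Applying $\Pi$ gives \eqref{eq:rough}. Applying $\alpha_\pm$ gives $\ell^2\dot\alpha_\pm=\pm e_0\alpha_\pm+O(\mu^2)$. Since $\ell^2|\dot\mu|\lesssim\mu^2$, this proves \eqref{eq:modes}.
\end{proof}

\section{The moving frame}\label{sec:frame}

In Sections~\ref{sec:frame}--\ref{sec:mono}, $u$ is an admissible solution. The bounds \eqref{eq:rough} are too weak for the virial identity. We first replace $L$ by a local center of mass and remove the local momentum.

\subsection{Center and velocity}
Let $g_0=e^{-i\theta}u-W^0$. On $|x-Lp|\le L/5$ we have $\|\nabla g_0\|_2+\|g_0\|_4\lesssim\mu$. For $r\le L/5$, H\"older's and Hardy's inequalities then give
\begin{equation}\label{eq:local}
 \int_{|x-Lp|\le r}\bigl||u|^2-(W^0)^2\bigr|\lesssim r\ell\mu,\qquad
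 \int_{|x-Lp|\le r}|J(u)|\lesssim\ell\mu(\log L)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:center}
Let $\varrho(s)=s(\log s)^{-5/4}$. The function
\[
 f(s)=\int(x_1-s)\,\chi_{\varrho(s)}(x-sp)\,|u(t,x)|^2\dd x
\]
has a unique zero $L_*(t)$ in $|s-L|\le\varrho(L)/10$. It is $C^1$ in $t$, and $|L-L_*|\lesssim\varrho(L)^2/(L\log L)$.
\end{lemma}

\begin{proof}
The $s$-derivative of the weight equals $-1$ on $|x-sp|\le\varrho(s)$ and is bounded on the remaining shell. By \eqref{eq:W-int} and \eqref{eq:local}, the ball has mass $\sim\ell^2\log L$ and the shell has mass $O(\ell^2)$. Hence $-f'\sim\ell^2\log L$. The function $(W^0)^2$ contributes nothing to $f(L)$, so $|f(L)|\lesssim\varrho(L)^2\ell\mu$. The regularity follows from \eqref{eq:laws}.
\end{proof}

Set
\[
 \Theta=\log L_*,\qquad\rho=L_*\Theta^{-5/4},\qquad\rho_1=L_*\Theta^{-1/4},\qquad R=L_*\Theta^{2/9},\qquad b=L-L_* .
\]
Then $\ell^2\sim\Theta^{-1}$ and $|b|\lesssim\rho^2/(L\Theta)$. The logarithmic derivatives of the three radii are $O(|\dot L_*|/L)$. With $y=x-L_*p$, define
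\[
 \xi=\frac{\int\chi_{\rho_1}(y)J_1(u)}{\int\chi_{\rho_1}(y)|u|^2},\qquad
 w=\dot L_*-2\xi,\qquad
 v(t,y)=e^{-i\xi y_1-i\gamma}u(t,y+L_*p),
\]
where $\gamma$ is a primitive of $\xi\dot L_*-\xi^2$. The function $\xi$ is $C^1$, and $|\xi|\lesssim\Theta^{-1/2}L^{-1}$ by \eqref{eq:local}. A direct computation gives
\begin{equation}\label{eq:v}
 \partial_tv=-iE'(v)+w\,\partial_1v-i\dot\xi y_1v .
\end{equation}
For time-dependent weights, \eqref{eq:laws} becomes
\begin{align}
 \ddt\int a|v|^2&=2\int\nabla a\cdot J(v)+\int(\partial_ta-w\partial_1a)|v|^2,\label{eq:v-mass}\\
 \ddt\int Y\cdot J(v)&=\cV_Y(v)+\int(\partial_tY-w\partial_1Y)\cdot J(v)-\dot\xi\int Y_1|v|^2.\label{eq:v-mom}
\end{align}
By construction,
\begin{equation}\label{eq:frame}
 \int y_1\chi_\rho|v|^2=0,\qquad\int\chi_{\rho_1}J_1(v)=0 .
\end{equation}

In this frame the bubble has the complex amplitude $Z=\ell e^{i\vartheta}$, where $\vartheta=\theta-\gamma-\xi b$. Write
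\[
 v=P+h,\qquad P=e^{i\vartheta}W_\ell(y-bp),\qquad h=e^{i\vartheta}(h_1+ih_2).
\]
The remainder $h$ includes the other thirteen bubbles. Its rescaling is
\begin{equation}\label{eq:h-eps}
 \tilde h(y):=e^{-i\vartheta}\ell\,h(bp+\ell y)=e^{-i\ell\xi y_1}(W+\varepsilon)-W .
\end{equation}
The function $iy_1W$ is odd and imaginary, so $\cP(iy_1W)=0$. Since $\ell|\xi|\le\mu$, we obtain
\begin{equation}\label{eq:Ph}
 \cP\tilde h=\cP\varepsilon+O(\mu^2)=O(\mu^{3/2}).
\end{equation}

\subsection{Weighted norms}
Fix a small absolute constant $\delta>0$. Choose smooth positive functions $\varphi_{\rm in},\varphi_{\rm out}$ on $\R$ whose logarithmic derivatives $a$ satisfy $|a'|+|a''|\le\delta$, as follows:
\begin{itemize}
\item $\varphi_{\rm in}=1$ on $(-\infty,0]$, $-\frac9{10}\le a\le0$, and $a=-\frac9{10}$ near $+\infty$;
\item $\varphi_{\rm out}=1$ on $[0,\infty)$, $0\le a\le5$, and $a=5$ near $-\infty$.
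\end{itemize}
Put $\phi_0(y)=\varphi_{\rm in}(\log(|y|/\rho))$ and $\psi_0(x)=\varphi_{\rm out}(\log(|x|/R))$. The radii were chosen so that both weights are $o(1/\Theta)$ at distance $L$:
\begin{equation}\label{eq:weights}
 \phi_0\sim\Theta^{-9/8}\quad(|y|\sim L),\qquad\psi_0\sim\Theta^{-10/9}\quad(|x|\sim L).
\end{equation}
For a region $S$, let $\|f\|_S^2=\int_S(|\nabla f|^2+|f|^2/|y|^2)$. Define
\[
 \cN^2=\frac{\mu^2}\Theta+\int_{|y|\le L_*/10}\phi_0\Bigl(|\nabla h|^2+\frac{|h|^2}{|y|^2}\Bigr),\qquad
 \cK^2=\int_{|x|\ge2L_*}\psi_0\Bigl(|\nabla u|^2+\frac{|u|^2}{|x|^2}\Bigr).
\]
The bound on $g_0$, the identity \eqref{eq:h-eps} and $|\xi|\,\|W_\ell\|_{L^2(|y|\le L)}\lesssim\mu$ give $\|h\|_{\{|y|\le L_*/10\}}\lesssim\mu$. Hence
\begin{equation}\label{eq:N}
 \Theta^{-1/2}\mu\le\cN\lesssim\mu,\qquad\|\chi_{4\rho}h\|_{\Hone}\lesssim\cN .
\end{equation}
The first two inequalities will be used without comment. They imply that $\Theta^C\mu^3=o(\cN^2)$ for every $C$, and in particular that $\ell^4/\rho^4=o(\cN^2)$.

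For $\rho/2\le|y|\le L_*/10$ we also write
\[
 v=8Z|y|^{-2}+k .
\]
There $P=8Z|y-bp|^{-2}+O(\ell^3|y|^{-4})$, and therefore
\begin{equation}\label{eq:k-h}
 |\nabla^n(k-h)|\lesssim\Theta^{-1}\mu\rho^2|y|^{-3-n},\qquad n=0,1,2.
\end{equation}
The spherical mean of $|y-bp|^{-2}$ is $|y|^{-2}$ when $|y|>|b|$. Thus, for radial $f$ supported in this region,
\begin{equation}\label{eq:mean}
 \Bigl|\int(k-h)f\Bigr|\lesssim\ell^3\int|f||y|^{-4}.
\end{equation}
For $\rho\le r\le L_*/10$, let $S_r=\{r/2\le|y|\le r\}$ and $\nu(r)=\min\{\mu,(r/\rho)^{9/20}\cN\}$. Then $\|h\|_{S_r}+\|k\|_{S_r}\lesssim\nu(r)$. Since $r\mu\le\ell$,
\begin{equation}\label{eq:shell}
 \int_{S_r}\bigl(|k|+r|\nabla k|\bigr)\lesssim r^3\nu(r),\qquad
 \int_{S_r}|J(v)|\lesssim\ell\nu(r),\qquad
 \|v\|_{S_r}+\|v\|_{L^4(S_r)}\lesssim\frac\ell r .
\end{equation}
The sums over dyadic $r$ in this range are geometric:
\begin{equation}\label{eq:dyadic}
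 \sum\phi_0(r)\nu(r)\lesssim\cN,\qquad
 \sum\phi_0(r)\,r\,\nu(r)\lesssim L\Theta^{-9/16}\cN,\qquad
 \sum\phi_0(r)\,r\lesssim L\Theta^{-9/8}.
\end{equation}

\subsection{Estimates on the parameters}

\begin{lemma}\label{lem:param}
Let $Y'$ be a vector field supported in $|y|\le L_*/10$, with $Y'=p$ for $|y|\le\rho$ and $|Y'|\lesssim\phi_0$. Then
\begin{equation}\label{eq:momentum}
 \Bigl|\int Y'\cdot J(v)\Bigr|\lesssim\ell\,\Theta^{9/20}\cN .
\end{equation}
Moreover,
\begin{gather}
 |w|\lesssim\Theta^{-11/20}\frac\cN\ell,\qquad
 |\xi|+|\dot L_*|\lesssim\frac1{\Theta^{1/2}L}\le\frac\cN\ell,\qquad
 |\dot Z|+|\dot b|\lesssim\frac\cN\ell,\label{eq:param}\\
 |\dot\xi|\lesssim L^{-3},\qquad
 |\dot\xi|\int_{|y|\le L_*/10}\phi_0|y|\bigl(|v|^2+|P|^2\bigr)\lesssim\Theta^{-1/8}\cN^2.\label{eq:xidot}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:frame} we may replace $Y'$ by $Y'-\chi_{\rho_1}p$, which vanishes for $|y|\le\rho$. Since $\rho_1/\rho=\Theta$, \eqref{eq:momentum} follows from \eqref{eq:shell} and \eqref{eq:dyadic}.

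Apply \eqref{eq:v-mass} with $a=y_1\chi_\rho$. The left side vanishes, and $\int\partial_1a\,|v|^2\sim\ell^2\Theta$. By \eqref{eq:momentum},
\[
 \ell^2\Theta|w|\lesssim\ell\,\Theta^{9/20}\cN+(|\xi|+|w|)\,\ell^2\rho/L .
\]
This proves the first two bounds in \eqref{eq:param}.

Next apply \eqref{eq:v-mom} with $Y=\chi_{\rho_1}p$. The left side vanishes again. By \eqref{eq:shell}, all terms on the right but the last are $O(\ell^2\rho_1^{-3})$. Thus $|\dot\xi|\lesssim\Theta^{-1}\rho_1^{-3}\lesssim L^{-3}$. In the integral in \eqref{eq:xidot}, the ball $|y|\le\rho$ contributes $O(\ell^2(|b|\Theta+\rho))$, because $|y|\le|b|+|y-bp|$. The shells contribute $O(\ell^2L\Theta^{-9/8})$, which is larger. This gives \eqref{eq:xidot}.

Finally, \eqref{eq:h-eps} gives $\|\varepsilon\|_{L^4(|y|\le1)}\lesssim\cN+\ell|\xi|\lesssim\cN$. The last bound in \eqref{eq:param} now follows from \eqref{eq:rough} and the definitions of $b$ and $\vartheta$.
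\end{proof}

\section{The phase of the bubbles}\label{sec:phase}

This section shows that, up to a total derivative, the phase of a bubble turns with angular velocity $1/(\Theta L^2)$. Put
\[
 \Omega(y)=8(1-\chi_\rho(y))|y|^{-2},\qquad\beta=\int k\,\Delta\Omega .
\]
The function $\Delta\Omega$ is supported in $\rho\le|y|\le2\rho$, so $|\beta|\lesssim\cN/\rho$. Up to a constant, $\beta$ is the background field felt by the bubble. We compute it once from the inside and once from the outside.

\subsection{A regularized amplitude}

\begin{lemma}\label{lem:core}
There are a constant $m_0$ and a $C^1$ function $G$ with $|G|\lesssim\rho\cN$ such that
\[
 \Bigl(c_0\log\frac\rho\ell+m_0\Bigr)\dot Z+\dot G=-i\beta+O(\Theta^{1/2}\cN^2/\ell).
\]
\end{lemma}

\begin{proof}
Let $\Psi=\ell^{-1}W_\ell(y-bp)$, $\widetilde\Psi=\partial_\ell W_\ell(y-bp)=\Psi-2|P|^2$ and $\chi^b=\chi_\rho(y-bp)$. For $f=e^{i\vartheta}(f_1+if_2)$ define
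\[
 \cT f=e^{i\vartheta}\int(f_1\Psi+if_2\widetilde\Psi)\chi^b
 =\int f\Psi\chi^b-2ie^{i\vartheta}\int f_2|P|^2\chi^b .
\]
Put $G=\cT h$. H\"older's inequality and \eqref{eq:N} give $|G|\lesssim\rho\cN$.

We first bound $(\partial_t\cT)h$, using the second expression for $\cT$. We have $\ell|\partial_\ell\Psi|+\ell|\partial_\ell\widetilde\Psi|\lesssim|P|^2$ and $\||P|^2\|_{4/3}\sim\ell$. So the terms with $\dot\ell$ and $\dot\vartheta$ are $O(|\dot Z|\cN)$. The term with $\dot b$ is $O(|\dot b|\Theta^{1/2}\cN)$ by Hardy's inequality. The term with $\dot\rho$ is $O(|\dot L_*|\cN)$. By \eqref{eq:param}, all these are within the stated error.

It remains to apply $\cT$ to
\begin{equation}\label{eq:h}
 \partial_th=-iE'(v)-e^{i\vartheta}(\dot\ell\,\widetilde\Psi+i\ell\dot\vartheta\,\Psi)
 +(\dot b+w)\partial_1P+w\,\partial_1h-i\dot\xi y_1v .
\end{equation}
The second term gives $-\dot Z\int\Psi\widetilde\Psi\chi^b$, and this integral equals $c_0\log(\rho/\ell)+m_0+O(\ell^2/\rho^2)$. The third term gives zero by parity. The fourth gives $O(|w|\Theta^{1/2}\cN)$. The fifth gives $O(\cN^2/\ell)$ by \eqref{eq:xidot}.

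For the first term, let $\cL_\pm$ now denote the linearized operators at $|P|$. Then
\[
 -iE'(v)=e^{i\vartheta}(\cL_-h_2-i\cL_+h_1)+O(|P||h|^2+|h|^3),
\]
and the last part contributes $O(\cN^2/\ell)$. Since $\cL_-\Psi=\cL_+\widetilde\Psi=0$, the functions $\cL_-(\Psi\chi^b)$ and $\cL_+(\widetilde\Psi\chi^b)$ are supported in $|y|\sim\rho$. Both equal $\Delta\Omega+O(|b|\rho^{-5}+\ell^2\rho^{-6})$. The linear part therefore contributes $-i\int h\Delta\Omega+O(\cN/(L\Theta))$. By \eqref{eq:mean}, this is $-i\beta+O(\cN^2/\ell)$.
\end{proof}

The coefficient of $\dot Z$ depends on $\ell=|Z|$, and the form $\log|Z|\,\mathrm dZ$ is not closed. If we divided by this coefficient, its derivative would produce an error of order $\rho\cN^2/(\Theta\ell^2)$, which is far too large. The next proof avoids this loss by passing from scale $\ell$ to scale $\rho$ gradually.

\begin{proposition}\label{prop:z}
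There are $C^1$ functions $z$ and $m=(c_0+o(1))\Theta$ such that
\begin{gather}
 m\dot z=-i\beta+O(\Theta^{1/2}\cN^2/\ell),\label{eq:z-eq}\\
 |z-Z|\lesssim\frac{\rho\cN}\Theta,\qquad|\dot z|\lesssim\frac{\cN}{\rho\Theta},\qquad|\dot m|\lesssim\frac\cN{\rho\ell}.\label{eq:z}
\end{gather}
\end{proposition}

\begin{proof}
Choose a real $\eta\in C_c^\infty((\frac12,1))$ with $8\int\eta(|y|)|y|^{-2}\dd y=1$, and let $\eta_r=\eta(|y-bp|/r)$. For $\ell\le r\le\rho$, define the amplitude at scale $r$ by
\[
 A(t,r)=Z+\bigl(1-\chi(r/\ell)\bigr)\,r^{-2}\int h\,\eta_r .
\]
Thus $A(t,\ell)=Z$. Let $n(r)^2$ be the integral of $|\nabla h|^2+r^{-2}|h|^2$ over $r/2\le|y-bp|\le r$. By \eqref{eq:N} and Hardy's inequality,
\begin{equation}\label{eq:n}
 \sup_{\ell\le r\le\rho}n(r)^2+\int_\ell^\rho n(r)^2\frac{\dd r}r\lesssim\cN^2 .
\end{equation}
We claim that
\begin{equation}\label{eq:A}
 |A-Z|+r|\partial_rA|\lesssim r\,n(r),\qquad
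 |\partial_tA|\lesssim\frac{n(r)}r+\cN\Bigl(\frac\ell{r^2}+\frac1\rho\Bigr).
\end{equation}
The first bound is the Cauchy--Schwarz inequality. For the second, test \eqref{eq:h} against $r^{-2}\eta_r$.
\begin{itemize}
\item Since $E'(v)=-\Delta h+O(|P|^2|h|+|h|^3)$ and $|P|\lesssim1/r$ on the support of $\eta_r$, the first term gives $O(n(r)/r)$.
\item By the normalization of $\eta$, the second term gives $-\dot Z+O(|\dot Z|\ell^2/r^2)$. The third gives zero.
\item The fourth term and the motion of $\eta_r$ give $O((|w|+|\dot b|)n(r))=O(n(r)/L)$.
\item The fifth term gives $O(\ell\rho L^{-3})=O(\cN/L)$.
\end{itemize}
For $r\ge2\ell$ the two occurrences of $\dot Z$ in $\partial_tA$ cancel. For $r\le2\ell$ every term is $O(\cN/\ell)$. This proves \eqref{eq:A}. In particular $|A|\sim\ell$, and $A_*(t)=A(t,\rho(t))$ satisfies $|\dot A_*|\lesssim\cN/\rho$.

Let $\lambda=\log(|A|/|A_*|)$ and $B=\int_\ell^\rho\lambda\,\partial_rA\dd r$. Then $|B|\lesssim\rho\cN$. We differentiate in $t$ and integrate by parts in $r$. As $\lambda=0$ at $r=\rho$ and $A=Z$ at $r=\ell$,
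\[
 \dot B=-\log\frac\ell{|A_*|}\,\dot Z+\int_\ell^\rho(\partial_t\lambda\,\partial_rA-\partial_r\lambda\,\partial_tA)\dd r .
\]
By \eqref{eq:n} and \eqref{eq:A}, the last integral is bounded by
\[
 \frac C\ell\int_\ell^\rho n(r)\Bigl(\frac{n(r)}r+\frac{\ell\cN}{r^2}+\frac\cN\rho\Bigr)\dd r\lesssim\frac{\cN^2}\ell .
\]
Now set
\[
 m=c_0\log\frac\rho{|A_*|}+m_0,\qquad z=Z+\frac{G+c_0B}m .
\]
The bounds on $m$, $\dot m$ and $z-Z$ follow at once. Lemma~\ref{lem:core} becomes
\[
 m\dot Z+\dot G+c_0\dot B=-i\beta+O(\Theta^{1/2}\cN^2/\ell).
\]
Since $|G+c_0B||\dot m|\lesssim\cN^2/\ell$, this gives \eqref{eq:z-eq}. The right side of \eqref{eq:z-eq} is $O(\cN/\rho)$, which bounds $\dot z$.
\end{proof}

\subsection{The interaction}
Define
\[
 \Omega^\sharp(x)=\sum_j\sigma_j\Omega(x-L_*p_j),\qquad F=\frac{e^{-i\gamma}}{14}\int u\,\Omega^\sharp .
\]
By \eqref{eq:sums}, for $|x|\ge2L$ we have $|\Omega^\sharp|\lesssim L^2|x|^{-4}$ and $|\partial_t\Omega^\sharp|\lesssim|\dot L_*|L|x|^{-4}$. Writing $e^{-i\theta}u=U+g$, we find $|F|\lesssim\ell\log\Theta$.

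\begin{proposition}\label{prop:phase}
We have
\[
 \Imp(\bar z\dot z)+\ddt\frac{\Imp(\bar zF)}m=\frac{\mu^2}\Theta+o(\cN^2).
\]
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:F}
 \dot F=i\beta+ic_0\frac Z{L^2}+o(\Theta\cN^2/\ell).
\end{equation}
Note that $\ell/L^2\le\Theta\cN^2/\ell$. By \eqref{eq:nls} and symmetry,
\[
 \dot F=i\int e^{i\xi y_1}v\,\Delta\Omega+\frac{ie^{-i\gamma}}{14}\int|u|^2u\,\Omega^\sharp
 +\frac{e^{-i\gamma}}{14}\int u\,\partial_t\Omega^\sharp-i\dot\gamma F .
\]

Green's formula gives $\int|y|^{-2}\Delta\Omega=0$, and parity gives $\int y_1|y|^{-2}\Delta\Omega=0$. The first term is therefore $i\beta+O(\ell\xi^2+|\xi|\cN)=i\beta+O(\cN^2/\ell)$.

On the ball $|y|\le\rho$, the last identity in \eqref{eq:sums} gives $\Omega^\sharp=(4+o(1))L^{-2}$. On the same ball, $\int|u|^3\lesssim\ell$ and $e^{-i\gamma}\int|u|^2u=\frac{c_0}4Z+o(\ell)$, by \eqref{eq:W-int} and the bound on $g_0$. Outside the fourteen balls, $\|u\|_4\lesssim\ell/\rho$ and $\|\Omega^\sharp\|_4\lesssim1/\rho$. Hence the second term is $ic_0ZL^{-2}+o(\ell L^{-2})$.

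For the third term, consider first the part $-\dot L_*\partial_1\Omega+\dot\rho\,\partial_\rho\Omega$ of $\partial_t\Omega^\sharp$ on $|y|\le L_*/10$. The function $|y|^{-2}\partial_1\Omega$ is odd, so \eqref{eq:shell} gives
\[
 \Bigl|\int_{|y|\le L_*/10}e^{i\xi y_1}v\,\partial_1\Omega\Bigr|\lesssim(\ell|\xi|+\mu)\log\Theta,\qquad
 |\dot\rho|\int|v||\partial_\rho\Omega|\lesssim|\dot L_*|\mu .
\]
The same holds near the other points. What remains of $\partial_t\Omega^\sharp$ is $O(|\dot L_*|L(L+|x|)^{-4})$ and contributes $O(|\dot L_*|\mu)$. Thus the third term is $O(\Theta^{1/2}\log\Theta\,\cN^2/\ell)$. The fourth is $O(\log\Theta\,\cN^2/\ell)$ by \eqref{eq:param}. This proves \eqref{eq:F}.

When we add \eqref{eq:z-eq} and \eqref{eq:F}, $\beta$ cancels. Multiplying by $\bar z/m$ and taking imaginary parts, we get
\[
 \Imp(\bar z\dot z)+\frac{\Imp(\bar z\dot F)}m=\frac{\mu^2}\Theta+o(\cN^2).
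\]
Finally, by \eqref{eq:z},
\[
 |F|\Bigl|\ddt\frac zm\Bigr|\lesssim\frac{\ell\cN\log\Theta}{\rho\Theta^2}\lesssim\Theta^{-1/4}\log\Theta\,\cN^2 .\qedhere
\]
\end{proof}

\section{The monotonicity formula}\label{sec:mono}

We use the vector fields
\[
 Y=\phi\,y,\quad\phi=\phi_0\,\chi_{L_*/20},\qquad\qquad
 X=x-Y^{\rm out},\quad Y^{\rm out}=\psi_0(1-\chi_{2L_*})\,x .
\]
Both $X$ and $Y$ have compact support. The functional will be the virial of the cluster, defined by $X$, minus the internal virials of the bubbles, defined by $Y$.

\subsection{Coercivity of the weighted forms}
Put $V_P(h)=\int_{|y|\le\rho}|P|^2(3h_1^2+h_2^2)$.

\begin{lemma}\label{lem:forms}
There is $c>0$ such that
\[
 q_Y(h)-V_P(h)\ge c\Bigl(\cN^2-\frac{\mu^2}\Theta\Bigr)-o(\cN^2),\qquad
 q_{Y^{\rm out}}(u)\ge c\,\cK^2-o(\cN^2).
\]
\end{lemma}

\begin{proof}
Write $y=e^s\omega$ with $\omega\in\mathbb S^3$, and let $f=|y|h$. For a weight $\varphi(s)$, we have $\dv(\varphi y)=4\varphi+\varphi_s$. An integration by parts gives
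\begin{equation}\label{eq:EF}
 q_{\varphi y}(h)=\iint(\varphi+\varphi_s)|f_s|^2+\varphi|\nabla_\omega f|^2
 +\Bigl(\varphi-\frac{\varphi_{ss}}2-\frac{\varphi_{sss}}4\Bigr)|f|^2\dd s\dd\omega .
\end{equation}
For the weights $\phi_0$ and $\psi_0$, the first coefficient is $(1+a)\varphi$ and the last is $(1-\frac{a^2}2-\frac{a^3}4+O(\delta))\varphi$.

Let $I_1$ and $I_2$ be the integrals of $\phi_0(|f_s|^2+|\nabla_\omega f|^2+|f|^2)$ over $|y|\le\rho$ and over $\rho\le|y|\le L_*/10$. Then $I_1+I_2\sim\cN^2-\mu^2/\Theta$. Using $-\frac9{10}\le a\le0$, and \eqref{eq:weights} where $\phi\ne\phi_0$, we obtain
\[
 q_Y(h)\ge I_1+\tfrac1{10}I_2-C\Theta^{-9/8}\mu^2 .
\]
Let $\tilde\chi$ be a logarithmic cutoff between $\rho\Theta^{-1/2}$ and $\rho$. Note that $|b|\ll\rho\Theta^{-1/2}$. By \eqref{eq:EF} with $\varphi=1$, $\|\nabla(\tilde\chi h)\|_2^2\le(1+o(1))I_1$. Inserting $\tilde\chi$ changes $V_P(h)$ by $o(\cN^2)$ and $\cP\tilde h$ by $O(\mu^2)$. Lemma~\ref{lem:coercive} and \eqref{eq:Ph} then give $V_P(h)\le(1-c)I_1+o(\cN^2)$. This proves the first inequality.

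For the second, let $\tilde u=(1-\chi_{2L_*})u$ and $f=|x|\tilde u$. By \eqref{eq:weights},
\[
 q_{Y^{\rm out}}(u)=q_{\psi_0x}(\tilde u)+O(\Theta^{-10/9}\mu^2),
\]
and replacing $u$ by $\tilde u$ in $\cK^2$ causes an error of the same size. Completing the square in \eqref{eq:EF} and integrating by parts, we find
\[
 q_{\psi_0x}(\tilde u)=\iint\psi_0\Bigl[(1+a)\Bigl|f_s+\frac a2f\Bigr|^2+|\nabla_\omega f|^2-8|f|^2
 +\Bigl(9-\frac{a^2}4+O(\delta)\Bigr)|f|^2\Bigr].
\]
Since $f$ has no harmonics of degree $0$ or $1$, we have $\int|\nabla_\omega f|^2\dd\omega\ge8\int|f|^2\dd\omega$. Also $9-a^2/4\ge11/4$. So the form controls $\iint\psi_0(|f_s|^2+|\nabla_\omega f|^2+|f|^2)$, as required.
\end{proof}

\subsection{The linear term}
Let $\zeta=8|y|^{-2}\,y\cdot\nabla\phi$ and $H=\int v\zeta$. The function $\zeta$ is radial and supported in $\rho\le|y|\le L_*/10$. It satisfies
\[
 |\nabla^n\zeta|\lesssim\phi_0|y|^{-2-n},\qquad
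 |\partial_t\zeta|\lesssim|\dot L_*|L^{-1}\phi_0|y|^{-2},\qquad\int8|y|^{-2}\zeta=-c_0 .
\]

\begin{lemma}\label{lem:linear}
We have
\[
 \Rep\Bigl(\bar Z\int k\,\Delta\zeta\Bigr)=\ddt\Bigl[\Imp(\bar zH)+\frac{c_0}m\Imp(\bar zF)\Bigr]-c_0\frac{\mu^2}\Theta+o(\cN^2).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:v},
\[
 \dot H=i\int v\Delta\zeta+w\int\zeta\,\partial_1v+\int v\,\partial_t\zeta+i\int|v|^2v\zeta-i\dot\xi\int y_1v\zeta .
\]
The function $8Z|y|^{-2}$ contributes nothing to the first three terms: it is harmonic and even, and $\int|y|^{-2}\zeta$ is constant. By \eqref{eq:shell}, \eqref{eq:dyadic} and Lemma~\ref{lem:param}, the last four terms are bounded by constant multiples of
\[
 |w|\cN,\qquad|\dot L_*|\Theta^{-9/16}\cN,\qquad\ell^3\rho^{-4},\qquad\Theta^{-1/8}\cN^2/\ell .
\]
Hence $\dot H=i\int k\Delta\zeta+o(\cN^2/\ell)$. The same estimates and \eqref{eq:z} give
\[
 \Bigl|\int k\Delta\zeta\Bigr|\lesssim\frac\cN\rho,\qquad|H+c_0z|\lesssim L\Theta^{-9/16}\cN .
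\]
Thus $|z-Z||\int k\Delta\zeta|\lesssim\Theta^{-1}\cN^2$ and $|\dot z||H+c_0z|\lesssim\Theta^{-5/16}\cN^2$. It follows that
\[
 \ddt\Imp(\bar zH)=\Rep\Bigl(\bar Z\int k\,\Delta\zeta\Bigr)+c_0\Imp(\bar z\dot z)+o(\cN^2).
\]
Proposition~\ref{prop:phase} completes the proof.
\end{proof}

\subsection{Virial monotonicity and the flux of mass}
Define
\[
 \cD=\int X\cdot J(u)-14\Bigl[\int Y\cdot J(v)+\Imp(\bar zH)+\frac{c_0}m\Imp(\bar zF)\Bigr].
\]

\begin{proposition}[Monotonicity]\label{prop:mono}
There is $c>0$ such that, for $L_0$ large, every admissible solution satisfies
\begin{gather}
 \dot\cD\le-4\bigl(14E(W)-E(u)\bigr)-c\,(\cN^2+\cK^2),\label{eq:mono}\\
 \cD=14L_*\xi\int\chi_{\rho_1}|v|^2+O(\Theta^{-5/9}),\qquad|\cD|\lesssim\Theta^{-1/2}.\label{eq:D-size}
\end{gather}
\end{proposition}

\begin{proof}
Let $I_4=\int_{|y|\le\rho}|v|^4$. The integral of $|u|^4$ outside the fourteen balls $|x-L_*p_j|\le\rho$ is $O(\ell^4/\rho^4)=o(\cN^2)$.

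\emph{Step 1: the outer virial.} For the field $x$ we have $\cV_x(u)=4E(u)-\|u\|_4^4$. The field $\partial_tX$ is supported in $2L_*\le|x|\le R$, where it is $O(|\dot L_*|L^{-1}\psi_0|x|)$. Hence
\[
 \Bigl|\int\partial_tX\cdot J(u)\Bigr|\lesssim\frac{R^2}{\Theta^{1/2}L^2}\cK^2\lesssim\Theta^{-1/18}\cK^2 ,
\]
and therefore
\begin{equation}\label{eq:outer}
 \ddt\int X\cdot J(u)=4E(u)-14I_4-2q_{Y^{\rm out}}(u)+o(\cN^2+\cK^2).
\end{equation}

\emph{Step 2: the inner virial.} In \eqref{eq:v-mom}, the term with $w$ is $O(\Theta^{-1/10}\cN^2)$ by \eqref{eq:momentum} and \eqref{eq:param}. The term with $\dot\xi$ is $O(\Theta^{-1/8}\cN^2)$ by \eqref{eq:xidot}. The field $\partial_tY$ vanishes for $|y|\le\rho$ and is $O(|\dot L_*|L^{-1}\phi_0|y|)$. Its contribution is $O(\Theta^{-9/16}\cN^2)$ by \eqref{eq:shell} and \eqref{eq:dyadic}. Hence
\begin{equation}\label{eq:inner}
 \ddt\int Y\cdot J(v)=2q_Y(v)-2I_4+o(\cN^2).
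\end{equation}

\emph{Step 3: expansion at the bubble.} Since $\cV_Y(P)=0$, we have $q_Y(P)=\|W\|_4^4+o(\cN^2)$. Also
\[
 I_4=\|W\|_4^4+4\Rep\int_{|y|\le\rho}|P|^2P\bar h+2V_P(h)+o(\cN^2).
\]
Let $\mathcal S$ be the symmetric differential operator with $q_Y(f)=\langle\mathcal Sf,f\rangle$. For $|y|\le\rho$ we have $\mathcal SP=-\Delta P=|P|^2P$. For $|y|\ge\rho$, formula \eqref{eq:EF} gives
\[
 \mathcal S(8|y|^{-2})=8|y|^{-4}\Bigl(\frac{\phi_{ss}}2-\frac{\phi_{sss}}4\Bigr)=-\frac14\Delta\zeta .
\]
In this region the difference $P-8Z|y|^{-2}=k-h$ contributes $O(\mu\cN/\Theta)$ to $\langle\mathcal SP,h\rangle$, by \eqref{eq:k-h}. Using also \eqref{eq:mean}, we obtain
\[
 4\langle\mathcal SP,h\rangle=4\Rep\int_{|y|\le\rho}|P|^2P\bar h-\Rep\Bigl(\bar Z\int k\,\Delta\zeta\Bigr)+o(\cN^2).
\]
As $\|W\|_4^4=4E(W)$, these identities give
\begin{equation}\label{eq:expand}
 2q_Y(v)-I_4=4E(W)-\Rep\Bigl(\bar Z\int k\,\Delta\zeta\Bigr)+2\bigl(q_Y(h)-V_P(h)\bigr)+o(\cN^2).
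\end{equation}
We now combine \eqref{eq:outer}, \eqref{eq:inner}, \eqref{eq:expand} and Lemma~\ref{lem:linear}:
\[
 \dot\cD=4\bigl(E(u)-14E(W)\bigr)-14c_0\frac{\mu^2}\Theta-28\bigl(q_Y(h)-V_P(h)\bigr)-2q_{Y^{\rm out}}(u)+o(\cN^2+\cK^2).
\]
Lemma~\ref{lem:forms} gives \eqref{eq:mono}.

\emph{Step 4: the size of $\cD$.} The bracket in the definition of $\cD$ is $O(\ell^2)$, by \eqref{eq:local}, \eqref{eq:shell} and the bounds on $H$ and $F$. By symmetry and the definition of $\xi$, the main term in \eqref{eq:D-size} equals $\int X'\cdot J(u)$, where
\[
 X'=\sum_j\chi_{\rho_1}(x-L_*p_j)L_*p_j .
\]
We estimate $\int(X-X')\cdot J(u)$ in three regions.
\begin{itemize}
\item On the balls $|x-L_*p_j|\le\rho_1$ we have $|X-X'|\le\rho_1$. By \eqref{eq:local} they contribute $O(\ell^2\Theta^{1/4})$.
\item On the rest of $|x|\le2L$ we have $\int|J(u)|\lesssim\ell\mu\log\Theta$. This region contributes $O(\ell^2\log\Theta)$.
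\item The region $|x|\ge2L$ contributes $O(R^2\mu^2)=O(\ell^2\Theta^{4/9})$, by Hardy's inequality.
\end{itemize}
Since $\ell^2\sim\Theta^{-1}$ and $\int\chi_{\rho_1}|v|^2\sim1$, this proves \eqref{eq:D-size}.
\end{proof}

\begin{corollary}[Retention of mass]\label{cor:mass}
Let $u$ be admissible on $[t_1,t_2]$, and let $M_R=\int\chi_R|u|^2$. Then the three quantities
\[
 \int_{t_1}^{t_2}\Bigl(14E(W)-E(u)+\frac1{L^2\log^2L}\Bigr)\dd t,\qquad
 \bigl[M_R\bigr]_{t_1}^{t_2},\qquad\bigl[\ell^2\log L\bigr]_{t_1}^{t_2}
\]
are $O\bigl((\log L(t_1))^{-1/2}+(\log L(t_2))^{-1/2}\bigr)$.
\end{corollary}

\begin{proof}
We have $\cN^2\gtrsim(L\log L)^{-2}$, and \eqref{eq:laws} gives
\[
 |\dot M_R|\lesssim(1+R^2|\dot L_*|/L)\,\cK^2\lesssim\cK^2 .
\]
Integrating \eqref{eq:mono} proves the first two bounds. Lemma~\ref{lem:U} and $\|g\|_{\Hone}\lesssim\mu$ give
\[
 M_R=M(U)+O(\ell L\mu+R^2\mu^2)=14c_0\ell^2\log L+O(\Theta^{-5/9}),
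\]
which proves the third.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We now fix $L_0$ sufficiently large.

\begin{proposition}[Approximating solutions]\label{prop:shoot}
For every integer $n>L_0$ there is a solution $u_n$, admissible on an interval $[0,T_n]$, whose parameters satisfy $L_n(0)=L_0$ and $L_n(T_n)=n$. Moreover, $M(u_n)$ is bounded, and $M(u_n)-M_R(T_n)\to0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
We construct the conjugate time reversal of $u_n$. Start from $\theta=0$, $L=n$ and $\ell=(\log n)^{-1/2}$.

Consider functions invariant under all orthogonal maps that fix $p$. On them $\cP$ has five nontrivial components. These are linearly independent, as one sees by testing on $\mathcal Z$ and on $\cY_\pm$. By density, there is a five-dimensional space of such functions in $C_c^\infty$ on which these components form an isomorphism. Choose $O_j\in\mathfrak G$ with $O_jp=p_j$. For $f$ in this space, consider the symmetric initial datum
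\[
 U_{\ell,L}+\sum_j\frac{\sigma_j}\ell\,f\Bigl(\frac{O_j^{-1}x-Lp}\ell\Bigr).
\]
The map $f\mapsto\cP\varepsilon$ is affine and equals $\cP f+O(\mu^2(1+\|f\|))$. For $\tau\in[-1,1]$ we can therefore choose $f$, continuously in $\tau$, with $\|f\|\lesssim\mu^{3/2}$ and
\[
 \Pi\varepsilon=0,\qquad\alpha_-(\varepsilon)=0,\qquad\alpha_+(\varepsilon)=\tau\mu^{3/2}.
\]
By Lemma~\ref{lem:U}, these data have energy strictly below $14E(W)$. Their mass is bounded, and their mass outside $|x|\le R$ is $O(\ell^2)$.

Let $T(\tau)$ be the supremum of the times $T$ such that the solution is admissible on $[0,T]$. It is finite by the first bound of Corollary~\ref{cor:mass}. Since $|\dot L|\lesssim1/L$, the scale $\ell$ stays bounded below up to $T(\tau)$. By (LT), the solution and its parameters extend beyond $T(\tau)$. On $[0,T(\tau)]$, Lemma~\ref{lem:mod} and Corollary~\ref{cor:mass} give
\[
 \|g\|_{\Hone}\lesssim\mu,\qquad|\alpha_-(\varepsilon)|\le\tfrac12\mu^{3/2},\qquad|\ell^2\log L-1|\lesssim(\log L_0)^{-1/2}.
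\]
These strictly improve the corresponding conditions in \eqref{eq:adm}.

Suppose that $L>L_0$ on $[0,T(\tau)]$ for every $\tau$. Then $\alpha_+(\varepsilon)/\mu^{3/2}=\pm1$ at time $T(\tau)$. By \eqref{eq:modes}, this quotient leaves $[-1,1]$ transversally whenever it reaches $\pm1$. Hence $T(\pm1)=0$, and both $T(\tau)$ and the exit value are continuous in $\tau$. We obtain a continuous map $[-1,1]\to\{-1,1\}$ that fixes the endpoints, which is impossible.

So for some $\tau$ the solution reaches $L=L_0$ at a time $T_n\le T(\tau)$. We set $u_n(t)=\overline{u(T_n-t)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bubbles}]
\emph{Step 1: the limit.} Since $|\dot L_n|\lesssim1$, we have $T_n\to\infty$. After a phase rotation, $\theta_n(0)=0$. On each bounded interval, the parameters are equi-Lipschitz by \eqref{eq:rough}, and $\ell_n$ is bounded below. By (LT), $u_n$ is bounded there in $L^\infty_tH^1$ and in the $\Hone$ Strichartz spaces. Also $\partial_tu_n$ is bounded in $L_t^\infty H^{-1}$.

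Along a subsequence, the parameters converge locally uniformly and $u_n(t)\rightharpoonup u(t)$ in $H^1$ for every $t\ge0$. By Rellich's theorem, $u$ solves \eqref{eq:nls}. It inherits the Strichartz bounds, so it is a strong solution in $C([0,\infty);H^1)$.

The symmetry, the condition $\Pi\varepsilon=0$ and the bounds \eqref{eq:adm} pass to the weak limit. By the Brezis--Lieb lemma,
\[
 E(u_n)-E(u)-E(u_n(0)-u(0))\to0 .
\]
The last energy is nonnegative for large $n$, because $u_n(0)-u(0)$ is small in $\Hone$. Hence $E(u)\le14E(W)$, and $u$ is admissible on $[0,\infty)$. Its momentum vanishes by symmetry.

\emph{Step 2: convergence.} Corollary~\ref{cor:mass}, applied to $u$, gives $E(u)=14E(W)$ and $\int_0^\infty(L\log L)^{-2}\dd t<\infty$. Since $L$ is Lipschitz, $L\to\infty$. Thus $\|g\|_{\Hone}\lesssim\mu\to0$.

Next apply Corollary~\ref{cor:mass} to $u_n$ on $[t,T_n]$ and let $n\to\infty$. With Proposition~\ref{prop:shoot} and conservation of mass, we obtain
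\[
 \int_{|x|\ge3R(t)}|u(t)|^2\lesssim\Theta(t)^{-1/2}.
\]
Also $\int_{|x|\ge3R}U^2\lesssim\ell^2$ and $\int_{|x|\le3R}|g|^2\lesssim R^2\mu^2\lesssim\Theta^{-5/9}$. Therefore $\|g\|_2\to0$. Lemma~\ref{lem:U} now gives
\begin{equation}\label{eq:mass-limit}
 14c_0\,\ell^2\log L\to M(u).
\end{equation}

\emph{Step 3: the rate.} By \eqref{eq:D-size}, $\cD\to0$. By \eqref{eq:param}, $|\dot\Theta|\lesssim\Theta^{-1/2}L^{-2}$. Integrating \eqref{eq:mono} from $t$ to $\infty$, we get
\[
 \cD(t)\gtrsim\int_t^\infty\frac{\dd s}{L^2\Theta^2}\gtrsim\int_t^\infty\frac{|\dot\Theta|}{\Theta^{3/2}}\dd s\ge2\,\Theta(t)^{-1/2}.
\]
For large $t$, \eqref{eq:D-size} then gives $L_*\xi\sim\Theta^{-1/2}$. Since $L_*|w|\lesssim\Theta^{-11/20}$, we conclude that $L_*\dot L_*\sim(\log L_*)^{-1/2}$. Hence $L^2\sim t(\log t)^{-1/2}$. In particular $\log L/\log t\to\frac12$, and \eqref{eq:mass-limit} becomes $\ell^2\log t\to M(u)/(7c_0)$.
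\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
Let $u$ be the solution of Theorem~\ref{thm:bubbles}. The boosted solution $u^\kappa$ is bounded in $H^1$. Since $u$ has zero momentum,
\[
 E(u^\kappa)=14E(W)+\tfrac12|\kappa|^2M(u).
\]
Choose $\kappa$ so that this equals $\mathcal E$. We show that $u^\kappa$ has the three properties.

Because $\ell(t)\to0$, we have
\begin{equation}\label{eq:weak}
 e^{-it\Delta}W_{\ell(t)}(\cdot-x(t))\rightharpoonup0\quad\text{in }\Hone
\end{equation}
for any centers $x(t)$. This is seen by testing against functions with compact Fourier support. Thus $e^{-it\Delta}u(t)\rightharpoonup0$ in $\Hone$, and also in $H^1$, where it is bounded. Property (1) follows from the identity $e^{-it\Delta}u^\kappa(t)=e^{i\kappa\cdot x}e^{-it\Delta}u(t)$.

By dominated convergence, $\|(e^{i\kappa\cdot x}-1)W_\ell\|_4\to0$ as $\ell\to0$. This gives (2) with $x_j=2\kappa t+Lp_j$. Let $\Sigma(t)$ be the sum of ground states in (2). Its terms decouple, so $E(\Sigma(t))\to14E(W)$.

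Suppose finally that \eqref{eq:resolve} holds for $u^\kappa$ along $t_n\to\infty$. Let $r_n$ be the sum of profiles in \eqref{eq:resolve} minus $\Sigma(t_n)$. The dispersive estimate and density give $\|e^{it\Delta}u_+\|_4\to0$. By (2), $\|r_n\|_4\to0$.

Pass to a subsequence along which the $Q_n^k$ and the phases converge, and along which any two sequences of scales and centers either have convergent relative parameters or are asymptotically orthogonal. Grouping the terms of the first kind, we write $r_n$ as a finite sum of rescaled and translated fixed functions $\widetilde Q^k$ with orthogonal parameters, plus an error tending to zero in $\Hone$. Then
\[
 \sum_k\|\widetilde Q^k\|_4^4=\lim_{n\to\infty}\|r_n\|_4^4=0 .
\]
Hence $r_n\to0$ in $\Hone$, that is,
\[
 u^\kappa(t_n)-e^{it_n\Delta}u_+-\Sigma(t_n)\to0\quad\text{in }\Hone .
\]
Apply $e^{-it_n\Delta}$ and take weak limits. Property (1) and \eqref{eq:weak} give $u_+=0$. Therefore
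\[
 \mathcal E=\lim_{n\to\infty}E(\Sigma(t_n))=14E(W),
\]
a contradiction. This proves (3).
\end{proof}

\end{document}
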